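\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[mathscr]{euscript}
\usepackage[breaklinks,pdfstartview=FitH]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Uniform but not coarse embeddability]{Uniform but not coarse embeddability between separable uniformly convex spaces}
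\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct separable uniformly convex Banach spaces $X,Y$ such that $X$ embeds uniformly into $Y$ but does not embed coarsely into $Y$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\|\cdot\|_X)$ and $(Y,\|\cdot\|_Y)$ be real Banach spaces. A uniform embedding of $X$ into $Y$ is a uniformly continuous injection whose inverse is uniformly continuous. A coarse embedding is a mapping $G:X\to Y$ for which one can find nondecreasing $\alpha,\beta:[0,\infty)\to[0,\infty)$, with $\alpha$ unbounded, such that
\begin{equation}\label{eq:coarse}
\forall\, x,x'\in X,\qquad \alpha(\|x-x'\|_X)\le \|G(x)-G(x')\|_Y\le \beta(\|x-x'\|_X).
\end{equation}
One notion constrains small distances and the other constrains large ones. But a Banach space looks the same at all scales, and it has long been asked whether an embedding of one kind exists exactly when an embedding of the other kind does. This question motivates Naor's work~\cite{Nao15} on extension from nets. It is stated as~\cite[Problem~1.1]{Bra17} and~\cite[Problem~12]{Ros23}; see~\cite{BL25,Das26} for recent accounts. For the related question on equivalences, Kalton~\cite{Kal12} found coarsely equivalent Banach spaces that are not uniformly homeomorphic.

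There is considerable evidence that uniform embeddability should imply coarse embeddability. The two notions coincide when $Y$ is a Hilbert space~\cite{AMM85,JR06,Ran06} and when $Y=\ell_\infty$~\cite{Kal11}. Rosendal~\cite{Ros17} proved that a uniform embedding of $X$ into $Y$ yields a coarse embedding of $X$ into $\ell_r(Y)$ for every $1\le r<\infty$, and that a bounded uniform embedding yields a coarse embedding into $Y\oplus Y$. Braga~\cite{Bra17} obtained a coarse embedding into $Y$ itself when $Y$ is minimal, and Rosendal~\cite{Ros23} did so whenever $Y$ contains an isomorphic copy of $Y\oplus Y$. This last result covers all the classical sequence and function spaces. We show that the implication is nevertheless false, even for spaces that are separable and uniformly convex.

\begin{theorem}\label{thm:main}
There exist separable uniformly convex Banach spaces $(X,\|\cdot\|_X)$ and $(Y,\|\cdot\|_Y)$ such that $X$ embeds uniformly into $Y$ but does not embed coarsely into $Y$. Moreover, $X$ is isomorphic to a subspace of $Y\oplus Y$, and the uniform embedding $F:X\to Y$ can be chosen so that
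\begin{equation}\label{eq:moduli}
\forall\, x,x'\in X,\qquad \frac{\min\{\|x-x'\|_X,1\}}{23}\le \|F(x)-F(x')\|_Y\le 6\|x-x'\|_X+\sqrt{2\|x-x'\|_X}.
\end{equation}
\end{theorem}

Thus the assumption on $Y$ in the theorem of~\cite{Ros23} cannot be removed. It also follows that $Y\oplus Y$ does not embed coarsely into $Y$, which is a nonlinear counterpart of Figiel's example~\cite{Fig72} of a reflexive space that is not isomorphic to its square. We do not know whether a coarse embedding into a uniformly convex space always yields a uniform embedding into that space. Nor do we know whether a uniform embedding into $Y$ always yields a coarse embedding into some finite power of $Y$.

The proof starts from an elementary problem about mappings of the plane. We write down a finite list of requirements, each of which compares distances in the plane with distances in the target. Their small-scale versions are all met by one explicit mapping. Their large-scale versions cannot all be met by a mapping that has a certain component of sublinear growth. To transfer this to Banach spaces, we assign the requirements at random to the coordinates of a high-dimensional space. We then add to the norm of $Y$ a term whose unit ball has small metric entropy. Because of this term, a mapping into $Y$ cannot adapt to the random assignment. It must act on coordinates of every kind by one and the same mapping of the plane, which then has to meet all the requirements. This is Proposition~\ref{prop:local} below.

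Several ingredients are borrowed. Playing a random norm against a small net of mappings goes back to Gluskin~\cite{Glu81}, and our entropy bound uses Maurey's empirical method~\cite{Pis81}. Keeping finite-dimensional blocks apart by means of decreasing exponents is Figiel's idea~\cite{Fig72}. To do this nonlinearly we use a metric cotype argument~\cite{MN08}, in the martingale form due to Eskenazis, Mendel and Naor~\cite{EMN19}. Lemma~\ref{lem:W} is an instance of Pisier's interpolation with a Hilbert space~\cite{Pis79}.

\section{Proof of Theorem~\ref{thm:main}}

Throughout, $p\eqdef 200$ and $q_n\eqdef 2p+1/n$. Euclidean norms are denoted $|\cdot|$. If $y=(y_j)_{j=1}^M$ is a sequence of vectors in Euclidean spaces, then $\|y\|_r\eqdef(\sum_j|y_j|^r)^{1/r}$. The sequence whose $j$th entry is $z$ and whose other entries vanish is denoted $ze_j$.

\subsection{Preliminaries}
For $r\ge 2$, say that a normed space $Z$ has property $(C_r)$ if
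$$
\forall\, y,z\in Z,\qquad \big(\|y\|^r+\|z\|^r\big)^{\frac1r}\le \Big(\frac{\|y+z\|^2+\|y-z\|^2}{2}\Big)^{\frac12}.
$$
This property implies uniform convexity, and it implies $(C_{r'})$ for $r'\ge r$. Hilbert spaces have $(C_2)$. If $2\le s\le r$, then an $\ell_s$-sum of spaces with $(C_r)$ has $(C_r)$, by Minkowski's inequality applied once to each side. If $Z$ has $(C_r)$ and $\e$ is uniformly distributed on $\{-1,1\}^m$, then every $h:\{-1,1\}^m\to Z$ satisfies
\begin{equation}\label{eq:walsh}
\sum_{j=1}^m\big\|\E[\e_jh(\e)]\big\|^r\le \big(\E\|h(\e)\|^2\big)^{\frac r2}.
\end{equation}
Indeed, write $h=h_0+\e_mh_1$ with $h_0,h_1$ independent of $\e_m$. Property $(C_r)$ of $L_2(Z)$ gives $\|h_0\|_{L_2}^r+\|h_1\|_{L_2}^r\le\|h\|_{L_2}^r$, and~\eqref{eq:walsh} follows by induction on $m$.

Given $N\in\N$, put $M\eqdef N^{20}$, so that $M^{1/p}=N^{1/10}$, and put $\Omega\eqdef\{-1/\sqrt N,1/\sqrt N\}^N\subset\R^N$. For $x=(x^{(1)},x^{(2)})\in\R^N\times\R^N=\R^{2N}$, $v\in\Omega$ and $a=(s,u)\in\R^2$, write
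$$
x(v)\eqdef\big(\langle x^{(1)},v\rangle,\langle x^{(2)},v\rangle\big)\in\R^2\qquad\text{and}\qquad a\otimes v\eqdef(sv,uv)\in\R^{2N}.
$$
For $h\in\R^N$ define $\chi_h:\Omega\to\C$ by $\chi_h(v)=e^{i\langle h,v\rangle}$. Let $\|\cdot\|_*$ be the gauge of the convex hull of the functions $e^{i\theta}\chi_h$, where $\theta\in\R$ and $h\in\R^N$. It is submultiplicative. The $k$th coordinate function on $\Omega$ equals $-i\chi_h/\sqrt N$ for $h=\frac\pi2\sqrt Ne_k$. Hence $\|\cdot\|_*$ is a norm on $\C^\Omega$, and
\begin{equation}\label{eq:characters}
\forall\, h,h'\in\R^N,\qquad \|\langle h,\cdot\rangle\|_*\le|h|\qquad\text{and}\qquad\|\chi_h-\chi_{h'}\|_*\le|h-h'|.
\end{equation}
The second estimate follows from the first by differentiating along the segment from $h$ to $h'$.

Suppose that distinct $v_1,\ldots,v_M\in\Omega$ are given. Define $\Phi x\eqdef(x(v_j))_{j=1}^M$ for $x\in\R^{2N}$. For $y\in\C^M$ let $\|y\|_*$ be the least value of $\|g\|_*$ among those $g:\Omega\to\C$ with $g(v_j)=y_j$ for all $j$. This norm is submultiplicative for the entrywise product. An element $y$ of $(\R^d)^M$ has $d$ coordinate sequences in $\R^M$, and $\|y\|_*$ denotes the largest of their norms.

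\begin{lemma}\label{lem:W}
There is a norm $\|\cdot\|_W$ on $(\R^d)^M$ that has $(C_p)$ and satisfies
$$
N^{-\frac1{10}}\|y\|_*\le\|y\|_W\le d\|y\|_*.
$$
\end{lemma}

\begin{proof}
Put $Z_0=(\C^M,\|\cdot\|_*)$. By John's theorem there is a complex Hilbert space $Z_1=(\C^M,\|\cdot\|_{Z_1})$ with $\|y\|_{Z_1}\le\|y\|_*\le\sqrt M\|y\|_{Z_1}$. Let $Z=[Z_0,Z_1]_{2/p}$ be the complex interpolation space (see~\cite[Chapters~4 and~5]{BL76}). Then $\|y\|_Z\le\|y\|_*\le M^{1/p}\|y\|_Z$. The operator $(y,z)\mapsto\frac12(y+z,y-z)$ has norm at most $1/\sqrt2$ from $\ell_2^2(Z_0)$ to $\ell_\infty^2(Z_0)$ and from $\ell_2^2(Z_1)$ to $\ell_2^2(Z_1)$. So it has norm at most $1/\sqrt2$ from $\ell_2^2(Z)$ to $\ell_p^2(Z)$, which is property $(C_p)$ for $Z$. Let $\|y\|_W$ be the $\ell_p$-sum of the $Z$-norms of the $d$ coordinate sequences of $y$.
\end{proof}

The following proposition is proved in Section~\ref{sec:local}.

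\begin{proposition}\label{prop:local}
Fix nonempty finite sets $\T$ and $A\subset\R^2$, integers $d,m\in\N$ and $\Lambda\ge1$. For all large enough $N$ there exist $v_1,\ldots,v_M\in\Omega$ and $\tau_1,\ldots,\tau_M\in\T$ with the following properties. First,
\begin{equation}\label{eq:frame}
\max_{i\ne j}|\langle v_i,v_j\rangle|\le N^{-\frac13}\qquad\text{and}\qquad\forall\,x\in\R^{2N},\quad|x|\le\sqrt{2N}\,\|\Phi x\|_p.
\end{equation}
Second, let $H:\R^{2N}\to(\R^d)^M$ be a $C^1$ mapping such that for all $x,h\in\R^{2N}$,
\begin{equation}\label{eq:hypotheses}
\|H(x+h)-H(x)\|_p\le\Lambda(1+\|\Phi h\|_p),\qquad\|H'(x)h\|_p\le N^{\frac18}|h|,\qquad\|H'(x)h\|_*\le N^2|h|.
\end{equation}
Then there exist $x\in\R^{2N}$, a mapping $\psi:A\to\R^d$, and a set $J\subset\{1,\ldots,M\}$ in which $\tau_j$ takes each value in $\T$ exactly $m$ times, such that
\begin{equation}\label{eq:local}
\forall\,(a_j)_{j\in J}\in A^J,\qquad\Big\|H\Big(x+\sum_{j\in J}a_j\otimes v_j\Big)-H(x)-\sum_{j\in J}\psi(a_j)e_j\Big\|_p\le1.
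\end{equation}
\end{proposition}

\subsection{The spaces}
We construct one block for each $n\in\N$, usually omitting the index $n$. Put $D_0=1$. Since $q_{n+1}<q_n$, we can choose an integer $D=D_n\ge\max\{2n,D_{n-1}\}$ so large that the integers $m\eqdef D^p$ and $k\eqdef\lceil2nm^{1/q_n}\rceil$ satisfy
\begin{equation}\label{eq:D choice}
36kD_{n-1}\le m^{1/q_{n+1}}.
\end{equation}
Put $d=2D+4$. We identify $\R^d$ with $\R\times\R\times\C\times\C^D$ and write its elements as $z=(z_0,z_1,z_2,z_3)$. Define $f:\R^2\to\R^d$ by
$$
f(s,u)\eqdef\big(s,u,e^{iu},b(s)\big),\qquad\text{where}\qquad b(s)\eqdef\frac1{\sqrt D}\big(e^{i\ell s/D}\big)_{\ell=1}^D.
$$
The curve $b$ is $1$-Lipschitz and lies in the unit sphere. Also,
\begin{equation}\label{eq:b}
|s-s'|\le D\implies|b(s)-b(s')|\ge\tfrac13\min\{|s-s'|,1\}.
\end{equation}
Indeed, with $\delta=|s-s'|$ we have $|b(s)-b(s')|^2=\frac4D\sum_{\ell=1}^D\sin^2(\frac{\ell\delta}{2D})$. If $\delta\le3$, this is at least $4\delta^2/(3\pi^2)\ge\delta^2/9$. If $3\le\delta\le D$, summing a geometric series shows that it is at least $2-2/(D\sin\frac\delta{2D})\ge1/2$.

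A \emph{type} is a pair $(P,Q)$ of linear mappings, defined on $\R^2$ and $\R^d$ respectively, with values in Euclidean spaces. Let $\mathscr W$ be a finite $\frac1n$-dense subset of $\{(w_2,w_3)\in\C\times\C^D:\ |w_2|\le\frac14,\ |w_3|=3\}$. Let $\T$ consist of the following types.
\begin{enumerate}[\quad(i)]
\item $P(s,u)=0$ and $Qz=0$.
\item $P(s,u)=s$ and $Qz=z_3$.
\item $P(s,u)=u$ and $Qz=(z_1,z_2)$.
\item $P(s,u)=u/\ell$ and $Qz=z_1/\ell$, for each $\ell\in\{1,\ldots,n\}$.
\item $P(s,u)=(s,u)$ and $Qz=(z_2,z_3)-z_1w$, for each $w\in\mathscr W$.
\end{enumerate}
In all cases $\|P\|\le1$ and $\|Q\|\le5$. For every $(P,Q)\in\T$ and $a,a'\in\R^2$ we have
\begin{equation}\label{eq:f upper}
|Q(f(a)-f(a'))|\le5|P(a-a')|
\end{equation}
and
\begin{equation}\label{eq:f lower}
|a-a'|\le D\implies|Q(f(a)-f(a'))|\ge\tfrac1{23}\min\{|P(a-a')|,1\}.
\end{equation}
Given~\eqref{eq:b}, only~\eqref{eq:f lower} for the types (v) needs an argument. Write $a=(s,u)$ and $a'=(s',u')$, and let $\theta$ be the length of
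$$
Q(f(a)-f(a'))=\big(e^{iu}-e^{iu'}-(u-u')w_2,\ b(s)-b(s')-(u-u')w_3\big).
$$
If $|u-u'|\ge1$, the second component has length at least $3-2=1$. Otherwise $|e^{iu}-e^{iu'}|\ge\frac34|u-u'|$, so the first component shows that $|u-u'|\le2\theta$. The second component then shows that $|b(s)-b(s')|\le7\theta$. By~\eqref{eq:b} we get $\min\{|a-a'|,1\}\le21\theta+2\theta$, as required.

Apply Proposition~\ref{prop:local} to these $\T,d,m$, with $A\eqdef(\frac1{2k}\Z^2)\cap[0,n]^2$ and $\Lambda\eqdef2nD$. In doing so, take
\begin{equation}\label{eq:N choice}
N=N_n\ge(ndm)^{100}.
\end{equation}
We obtain vectors $v_j$, types $\tau_j=(P_j,Q_j)$, the operator $\Phi=\Phi_n$, and the norm $\|\cdot\|_{W_n}$ of Lemma~\ref{lem:W}. Put $X_n=\R^{2N}$ and $Y_n=(\R^d)^M$. For $x\in X_n$ and $y\in Y_n$ define
$$
\sP_n(x)\eqdef\big\|(P_jx(v_j))_{j=1}^M\big\|_{q_n}\qquad\text{and}\qquad\sQ_n(y)\eqdef\big\|(Q_jy_j)_{j=1}^M\big\|_{q_n}.
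$$
Since $q_n\ge p$, we have $\sP_n(x)\le\|\Phi x\|_p$ and $\sQ_n(y)\le5\|y\|_p$. Let $\Pi y\in\C^M$ be the sequence of the $z_2$-components of the entries of $y$.

Let $X$ and $Y$ consist of those sequences $x=(x^n)_{n=1}^\infty\in\prod_nX_n$ and $y=(y^n)_{n=1}^\infty\in\prod_nY_n$ for which the following norms are finite.
\begin{align}
\|x\|_X^p&\eqdef\sum_{n=1}^\infty\Big(\sP_n(x^n)^p+\frac{\|\Phi_nx^n\|_p^p}{D_n^p}\Big),\nonumber\\
\|y\|_Y^p&\eqdef\sum_{n=1}^\infty\Big(\sQ_n(y^n)^p+\frac{\|y^n\|_p^p}{D_n^p}+\frac{\|y^n\|_{W_n}^p}{N_n^p}\Big)+\Big(\sum_{n=1}^\infty\frac{\|\Pi y^n\|_{2p}^{2p}}{D_n^p}\Big)^{\frac12}.\label{eq:Y}
\end{align}
Each of $X,Y$ is isometric to a closed subspace of a countable $\ell_p$-sum of separable Banach spaces with $(C_{q_1})$. So both are separable and uniformly convex.

\subsection{The embeddings}
For $x\in X_n$ put $F_n(x)\eqdef(f(x(v_j))-f(0))_{j=1}^M$, and for $x\in X$ put $F(x)\eqdef(F_n(x^n))_{n=1}^\infty$. Fix $x,x'\in X_n$ and write $h=x-x'$ and $y=F_n(x)-F_n(x')$.

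By~\eqref{eq:f upper} we have $\sQ_n(y)\le5\sP_n(h)$, and clearly $\|\Phi h\|_p\le\|y\|_p\le2\|\Phi h\|_p$. Each real coordinate of $f$ is either a coordinate of $a$ or has the form $a\mapsto\lambda\cos(\langle\zeta,a\rangle+\theta)$ with $|\lambda|,|\zeta|\le1$. Therefore $\|y\|_*\le|h|$ by~\eqref{eq:characters}. By Lemma~\ref{lem:W}, \eqref{eq:frame} and~\eqref{eq:N choice},
\begin{equation}\label{eq:W bound}
\frac{\|y\|_{W_n}}N\le\frac{d\sqrt{2N}}N\|\Phi h\|_p\le\frac{\|\Phi h\|_p}D.
\end{equation}
Finally, $\|\Pi y\|_{2p}^{2p}\le2^p\|\Phi h\|_p^p$ because $|e^{iu}-e^{iu'}|^2\le2|u-u'|$. Summing these estimates over $n$ shows that $F$ takes values in $Y$ and satisfies the upper bound in~\eqref{eq:moduli}.

For the lower bound, if $\|\Phi h\|_p\ge D$ then $\|y\|_p/D\ge1$. Otherwise~\eqref{eq:f lower} applies to every entry, and gives $\sQ_n(y)\ge\frac1{23}\min\{\sP_n(h),1\}$. In both cases
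$$
\sQ_n(y)^p+\frac{\|y\|_p^p}{D^p}\ge\frac1{23^p}\min\Big\{\sP_n(h)^p+\frac{\|\Phi h\|_p^p}{D^p},1\Big\}.
$$
Summing over $n$ completes the proof of~\eqref{eq:moduli}. In particular, $F$ is a uniform embedding.

To embed $X$ linearly into $Y\oplus Y$, fix a unit vector $\omega\in\C^D$ and replace $f$ by the two linear mappings $f_1(s,u)=(s,0,0,s\omega)$ and $f_2(s,u)=(0,u,0,0)$. For every $(P,Q)\in\T$ and $a\in\R^2$,
$$
|Pa|\le|Qf_1(a)|+|Qf_2(a)|\le5|Pa|\qquad\text{and}\qquad|a|\le|f_1(a)|+|f_2(a)|\le3|a|.
$$
The estimate~\eqref{eq:W bound} holds for $f_1$ and $f_2$ as before, and the last term of~\eqref{eq:Y} vanishes for them. So the two resulting operators from $X$ to $Y$ together form an isomorphic embedding into $Y\oplus Y$.

\subsection{There is no coarse embedding}\label{sec:no coarse}
Assume that $G:X\to Y$ satisfies~\eqref{eq:coarse}. Put $L\eqdef7\beta(1)+1$ and $B\eqdef18L$. The next lemma reduces matters to the plane. The constant $B$ in it does not depend on $n$.

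\begin{lemma}\label{lem:plane}
For every integer $n\ge L$ there is $\psi=(\psi_0,\psi_1,\psi_2,\psi_3):\{0,\ldots,n\}^2\to\R^d$ such that every type $(P,Q)$ of the $n$th block and all $a,a'\in\{0,\ldots,n\}^2$ satisfy
\begin{equation}\label{eq:plane}
\alpha(|P(a-a')|)-B\le|Q(\psi(a)-\psi(a'))|\le B(1+|P(a-a')|).
\end{equation}
In addition,
\begin{equation}\label{eq:sublinear}
\forall\,t\in\{1,\ldots,n\},\qquad|\psi_2(0,t)-\psi_2(0,0)|\le B\sqrt t.
\end{equation}
\end{lemma}

\begin{proof}
View $X_n$ as a subspace of $X$, and note that $\|h\|_X\le2\|\Phi h\|_p$ for $h\in X_n$. We first smooth the restriction of $G$ to $X_n$. Subdividing segments shows that $\|G(x)-G(x')\|_Y\le\beta(1)(1+\|x-x'\|_X)$. Let $\pi:X_n\to X_n$ be a Borel mapping with countable range such that $\|\pi(x)-x\|_X\le1$ for all $x$. Let $\gamma$ be a standard Gaussian vector in $\R^{2N}$. Each $\gamma(v_j)$ is a standard Gaussian vector in $\R^2$, so
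\begin{equation}\label{eq:gaussian norm}
\big(\E\|\Phi\gamma\|_p^p\big)^{\frac1p}\le15M^{\frac1p}=15N^{\frac1{10}}.
\end{equation}
By~\eqref{eq:N choice} it follows that $\E\|N^{-1/9}\gamma\|_X^2\le1$. Hence, for every $x\in X_n$, the random vector $U_x\eqdef G(\pi(x+N^{-1/9}\gamma))-G(x)$ satisfies $(\E\|U_x\|_Y^2)^{1/2}\le3\beta(1)$. Define $\overline G(x)\eqdef G(x)+\E U_x$. Being a convolution with a Gaussian density, $\overline G:X_n\to Y$ is smooth, and $\overline G'(x)h=N^{1/9}\E[\langle\gamma,h\rangle U_x]$. Thus for all $x,h\in X_n$,
\begin{equation}\label{eq:smoothed}
\alpha(\|h\|_X)-L\le\|\overline G(x+h)-\overline G(x)\|_Y\le L(1+\|h\|_X)\qquad\text{and}\qquad\|\overline G'(x)h\|_Y\le LN^{\frac19}|h|.
\end{equation}

Let $H:X_n\to Y_n$ be the $n$th component of $\overline G$. By~\eqref{eq:Y} and Lemma~\ref{lem:W}, every $y\in Y$ satisfies $\|y^n\|_p\le D\|y\|_Y$ and $\|y^n\|_*\le N^{11/10}\|y\|_Y$. Since $L\le n$, it follows from~\eqref{eq:N choice} and~\eqref{eq:smoothed} that $H$ satisfies~\eqref{eq:hypotheses}. Let $x,\psi,J$ be as in Proposition~\ref{prop:local}.

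We will use two consequences of the construction. Let $I\subset J$ have at most $m$ elements. Since $0\in A$, subtracting two instances of~\eqref{eq:local} shows that for all $(a_j),(a_j')\in A^I$,
\begin{equation}\label{eq:difference}
\Big\|H\Big(x+\sum_{j\in I}a_j\otimes v_j\Big)-H\Big(x+\sum_{j\in I}a_j'\otimes v_j\Big)-\sum_{j\in I}(\psi(a_j)-\psi(a_j'))e_j\Big\|_p\le2.
\end{equation}
Also, if $a_j\in\R^2$ and $|a_j|\le2n$ for $j\in I$, then by~\eqref{eq:frame} and~\eqref{eq:N choice} the $\|\cdot\|_p$-distance between $\Phi(\sum_ja_j\otimes v_j)$ and $\sum_ja_je_j$ is at most $2nmN^{1/10-1/3}\le1/2$. Hence
\begin{equation}\label{eq:X norm}
\Big\|\sum_{j\in I}a_j\otimes v_j\Big\|_X\le\big\|(P_ja_j)_{j\in I}\big\|_{q_n}+\frac1D\big\|(a_j)_{j\in I}\big\|_p+1.
\end{equation}

To prove the upper bound in~\eqref{eq:plane}, take $I=\{j\}$ with $\tau_j=(P,Q)$. Since $|a-a'|\le2n\le D$, it follows from~\eqref{eq:smoothed}, \eqref{eq:difference} and~\eqref{eq:X norm} that
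$$
|Q(\psi(a)-\psi(a'))|\le\sQ_n\big(H(x+a\otimes v_j)-H(x+a'\otimes v_j)\big)+10\le L(3+|P(a-a')|)+10.
$$

To prove~\eqref{eq:sublinear}, let $I$ consist of $\lceil(D/t)^p\rceil\le m$ indices of type (i), and put $h=\sum_{j\in I}(0,t)\otimes v_j$. Then $\|h\|_X\le3$ by~\eqref{eq:X norm}, so $\|\overline G(x+h)-\overline G(x)\|_Y\le4L$. By~\eqref{eq:difference} and the last term of~\eqref{eq:Y},
$$
\sqrt{D/t}\,|\psi_2(0,t)-\psi_2(0,0)|\le\|\Pi(H(x+h)-H(x))\|_{2p}+2\le4L\sqrt D+2.
$$
This gives~\eqref{eq:sublinear}.

It remains to prove the lower bound in~\eqref{eq:plane}. Let $[\,\cdot\,]$ be the norm obtained from~\eqref{eq:Y} by deleting the term $\sQ_n(y^n)^p$. Let $\tn{\cdot}$ be the norm obtained by deleting all the terms $\sQ_i(y^i)^p$ with $i\le n$. Then $\tn{\cdot}$ has $(C_{q_{n+1}})$. Since $\sQ_i(y^i)\le5\|y^i\|_p$ and $D_i\le D_{n-1}$ for $i<n$,
\begin{equation}\label{eq:three norms}
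\tn y\le[y]\le\|y\|_Y\le\sQ_n(y^n)+[y]\qquad\text{and}\qquad[y]\le6D_{n-1}\tn y.
\end{equation}
Let $I\subset J$ consist of the $m$ indices of type $(P,Q)$. Put $\Delta=(a'-a)/(2k)$, so that $|\Delta|\le\frac12m^{-1/q_n}$. For $\nu\in\{0,\ldots,2k\}^I$ the points $a+\nu_j\Delta$ belong to $A$, and we define
$$
g(\nu)\eqdef\overline G\Big(x+\sum_{j\in I}(a+\nu_j\Delta)\otimes v_j\Big).
$$
Since $m^{1/p}=D$, it follows from~\eqref{eq:X norm} and~\eqref{eq:smoothed} that $\|g(\nu)-g(\nu')\|_Y\le3L$ whenever $\|\nu-\nu'\|_\infty\le1$. Let $\e$ be uniformly distributed on $\{-1,1\}^I$. If $\nu_i$ is odd for all $i\ne j$, put $g_j(\nu)\eqdef\E g(\nu+\sum_{i\ne j}\e_ie_i)$. Then $\|g_j(\nu)-g(\nu)\|_Y\le3L$. If all the entries of $\nu$ are odd, we apply~\eqref{eq:walsh} to $\e\mapsto g(\nu+\e)-g(\nu)$ and obtain, by H\"older's inequality,
$$
\frac1m\sum_{j\in I}\tn{g_j(\nu+e_j)-g_j(\nu-e_j)}\le6Lm^{-1/q_{n+1}}.
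$$
Average this over all such $\nu$. We find $j\in I$ and odd integers $(\nu_i)_{i\ne j}$ for which the average of the $j$th summand over the $k$ odd values of $\nu_j$ is at most $6Lm^{-1/q_{n+1}}$. Let $\nu'$ and $\nu''$ be obtained by setting $\nu_j=0$ and $\nu_j=2k$, respectively. By the triangle inequality and~\eqref{eq:D choice},
$$
\tn{g_j(\nu')-g_j(\nu'')}\le6kLm^{-1/q_{n+1}}\le\frac L{6D_{n-1}}.
$$
By~\eqref{eq:three norms} we therefore have $[g(\nu')-g(\nu'')]\le L+6L$. The points of $X_n$ that correspond to $\nu'$ and $\nu''$ differ by $(a-a')\otimes v_j$, whose norm is at least $|P(a-a')|$. So~\eqref{eq:smoothed}, \eqref{eq:difference} and~\eqref{eq:three norms} give
$$
\alpha(|P(a-a')|)-L\le\|g(\nu')-g(\nu'')\|_Y\le|Q(\psi(a)-\psi(a'))|+10+7L.
$$
This is the lower bound in~\eqref{eq:plane}, since $L\ge1$.
\end{proof}

We can now reach a contradiction. Choose $R\in\N$ with $\alpha(R)\ge B+1$. Next choose $\ell\in\N$ so large that $t\eqdef\ell R$ satisfies
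$$
\alpha(t)>8B\qquad\text{and}\qquad\ell-B\ge4B(1+\sqrt t).
$$
Finally choose $n\ge\max\{L,t\}$ with $\alpha(n)-B\ge3B(1+t)$. Let $\psi$ be given by Lemma~\ref{lem:plane}, and put $z(s)\eqdef\psi(s,t)-\psi(0,0)$ for $s\in\{0,\ldots,n\}$.

By~\eqref{eq:plane} for the type (iv) with index $\ell$, we have $|z_1(0)|\ge\ell(\alpha(R)-B)\ge\ell$. By~\eqref{eq:sublinear}, $|z_2(0)|\le B\sqrt t$. By~\eqref{eq:plane} for the type (iii), $|z_1(s)|\le B(1+t)$ for all $s$, and any two values of $(z_1(s),z_2(s))$ are within distance $B$ of each other. Consequently,
\begin{equation}\label{eq:z1 z2}
\forall\,s\in\{0,\ldots,n\},\qquad\max\{4|z_2(s)|,4B\}\le\ell-B\le|z_1(s)|\le B(1+t).
\end{equation}
By~\eqref{eq:plane} for the type (ii),
$$
|z_3(0)|\le B<3|z_1(0)|,\qquad|z_3(n)|\ge\alpha(n)-B\ge3|z_1(n)|,\qquad|z_3(s)-z_3(s-1)|\le2B.
$$
Let $s\ge1$ be the smallest integer with $|z_3(s)|\ge3|z_1(s)|$, and write $z=z(s)$. Then
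$$
3|z_1|\le|z_3|\le3|z_1(s-1)|+2B\le3|z_1|+5B.
$$
The vector $w=(z_2/z_1,\ 3\,\sign(z_1)z_3/|z_3|)$ therefore satisfies $|(z_2,z_3)-z_1w|\le5B$. By~\eqref{eq:z1 z2} it lies within distance $1/n$ of some $w'\in\mathscr W$. Applying~\eqref{eq:plane} to the type (v) that corresponds to $w'$, we conclude that
$$
\alpha(t)-B\le|(z_2,z_3)-z_1w'|\le5B+\frac{B(1+t)}n\le7B.
$$
This contradicts the choice of $t$.\qed

\section{Proof of Proposition~\ref{prop:local}}\label{sec:local}

Put $\ell=m|\T|$, $\rho=\max_{a\in A}|a|$ and $\eta=1/(6\ell)$. Fix a finite set $\Psi$ of mappings from $A$ to $\R^d$ such that every mapping from $A$ to $\R^d$ that is bounded by $\Lambda(1+2\rho)$ is within uniform distance $\eta$ of an element of $\Psi$. Put $K=|\Psi|\cdot|\T|$. Below, $C$ denotes positive constants that depend only on $\T,A,d,m,\Lambda$, and $N$ is assumed to be large in terms of the same data.

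\subsection{A small net}
There is a set $\mathscr G$ of real functions on $\Omega$, with $|\mathscr G|\le\exp(N^{11})$, such that
\begin{equation}\label{eq:net}
\|g\|_*\le N^3\implies\min_{g'\in\mathscr G}\max_{v\in\Omega}|\mathrm{Re}\,g(v)-g'(v)|\le\frac1N.
\end{equation}
To see this, note that $\chi_h$ is $2\pi\sqrt N$-periodic in each coordinate of $h$. So if $\|g\|_*\le N^3$, then $\mathrm{Re}\,g(v)=N^3\E\cos(\langle h,v\rangle+\theta)$ for some random $(h,\theta)\in[0,2\pi\sqrt N]^N\times[0,2\pi]$. Replace the expectation by the average of $16N^9$ independent samples. By Hoeffding's inequality, the error at a given $v$ exceeds $1/(2N)$ with probability at most $2e^{-2N}$. Since $|\Omega|=2^N$, some choice of samples has error at most $1/(2N)$ at every $v$. Rounding all the coordinates of the samples down to multiples of $N^{-5}$ adds an error of at most $N^{-2}(\sqrt N+1)\le1/(2N)$. There are at most $(7N^6)^{16N^9(N+1)}\le\exp(N^{11})$ rounded averages, and we let $\mathscr G$ be the set of all of them.

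Let $\mathscr B$ be the family of all sets of the form
\begin{equation}\label{eq:sets}
\Big\{v\in\Omega:\ \max_{a\in A}|g_a(v)-\psi(a)|\le2\eta\Big\},
\end{equation}
where $\psi\in\Psi$ and each $g_a:\Omega\to\R^d$ has all its coordinates in $\mathscr G$. Then $|\mathscr B|\le\exp(N^{12})$.

\subsection{The random choice}
Let $(v_j,\tau_j)_{j=1}^M$ be independent and uniformly distributed on $\Omega\times\T$. We claim that, with probability tending to $1$ as $N\to\infty$, the estimates~\eqref{eq:frame} hold and so do the following two statements.
\begin{enumerate}[\quad(I)]
\item For all $S\in\mathscr B$ and $\tau\in\T$,
$$
|\{j:\ v_j\in S,\ \tau_j=\tau\}|\ge\frac{|\{j:\ v_j\in S\}|}{|\T|}-\frac MN.
$$
\item For every $V:\Omega\to\R^N$ whose coordinates belong to $\mathscr G$, there are fewer than $4N^{13}$ indices $j$ for which some $i\ne j$ satisfies $|V(v_i)|\le2N^{1/8}$ and $|\langle V(v_i),v_j\rangle|>N^{-1/3}$.
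\end{enumerate}

The first part of~\eqref{eq:frame} fails with probability at most $2M^2\exp(-N^{1/3}/2)$. The matrix $\frac NM\sum_jv_jv_j^{\mathsf T}$ has ones on its diagonal, and each of its other entries is an average of $M$ independent signs. With probability tending to $1$, all these entries are at most $1/(2N)$ in absolute value. In that case $\frac NM\sum_j|x(v_j)|^2\ge\frac12|x|^2$ for all $x$, which implies the second part of~\eqref{eq:frame}. By Hoeffding's inequality, (I) fails with probability at most $|\T|\cdot|\mathscr B|\exp(-N^{18}/2)$.

Suppose that (II) fails for a given $V$. For each offending $j$ choose a witness $i(j)\ne j$. Split $\{1,\ldots,M\}$ into two parts at random. Each offending $j$ lies in the first part, with $i(j)$ in the second, with probability $1/4$. So there is a set $I$ of $N^{13}$ offending indices such that $i(j)\notin I$ for all $j\in I$. There are at most $M^{2N^{13}}$ possibilities for $I$ and $(i(j))_{j\in I}$. Fix one of them and condition on $(v_i)_{i\notin I}$. The events that $i(j)$ is a witness for $j$ are then independent for $j\in I$, and by Hoeffding's inequality each has probability at most $2\exp(-N^{1/12}/8)$. Hence (II) fails with probability at most
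$$
|\mathscr G|^N\big(2M^2e^{-N^{1/12}/8}\big)^{N^{13}}\le e^{N^{12}-N^{13}}.
$$
This proves the claim. Fix a choice of $(v_j,\tau_j)_{j=1}^M$ with all these properties, and let $H=(H_j)_{j=1}^M$ satisfy~\eqref{eq:hypotheses}.

\subsection{Different indices do not interact}
Let $\xi$ and $\gamma$ be standard Gaussian vectors in $\R^{2N}$. By a change of variable and the Cauchy--Schwarz inequality, every Borel function $\phi\ge0$ satisfies
\begin{equation}\label{eq:shift}
\forall\,h\in\R^{2N},\qquad\E\phi(\xi+h)\le e^{|h|^2/2}\big(\E\phi(\xi)^2\big)^{\frac12}.
\end{equation}
Let $\Gamma_j$ be the operator on $(\R^d)^M$ that replaces the $j$th entry by $0$, and define
$$
c_j(x)\eqdef\max_{a\in\R^2,\ |a|\le1}\big\|\Gamma_jH'(x)(a\otimes v_j)\big\|_p.
$$
We claim that
\begin{equation}\label{eq:interaction}
\forall\,x\in\R^{2N},\qquad\frac1M\sum_{j=1}^Mc_j(x)^2\le2N^{-\frac25}.
\end{equation}
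The operator $H'(x)$ consists of $2d$ matrices of size $M\times N$, one for each factor of $\R^N\times\R^N$ and each coordinate of $\R^d$. Consider one of them, with rows $V_1,\ldots,V_M\in\R^N$. By~\eqref{eq:hypotheses}, we have $|V_i|\le N^{1/8}$ for all $i$, and each column has $\|\cdot\|_*$-norm at most $N^2$. Applying~\eqref{eq:net} to each column, we find $V$ as in (II) with $|V(v_i)-V_i|\le N^{-1/2}$ for all $i$. So, with fewer than $4N^{13}$ exceptions, every $j$ satisfies $|\langle V_i,v_j\rangle|\le2N^{-1/3}$ for all $i\ne j$. Taking the $2d$ matrices together, we see that $c_j(x)\le CM^{1/p}N^{-1/3}\le N^{-1/5}$ for all but $8dN^{13}$ indices $j$. The remaining indices satisfy $c_j(x)\le N^{1/8}$, and~\eqref{eq:interaction} follows.

Put $\bar c_j=(\E c_j(\xi)^2)^{1/2}$. Suppose that $a\in A$ and $|h|\le\ell\rho$. Integrating along a segment and using~\eqref{eq:shift}, we get
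\begin{equation}\label{eq:increment}
\E\big\|\Gamma_j\big(H(\xi+h+a\otimes v_j)-H(\xi+h)\big)\big\|_p\le C\bar c_j.
\end{equation}
Define $\theta_j(x,a)\eqdef H_j(x+a\otimes v_j)-H_j(x)$. For a set $J$ of $\ell$ indices, define
$$
\mathscr E(x,J)\eqdef\max_{(a_j)\in A^J}\Big\|H\Big(x+\sum_{j\in J}a_j\otimes v_j\Big)-H(x)-\sum_{j\in J}\theta_j(x,a_j)e_j\Big\|_p.
$$
Consider the vector inside this norm. Its part outside $J$ is that of a telescoping sum of $\ell$ increments of $H$ in the directions $a_j\otimes v_j$, $j\in J$. For $i\in J$, its $i$th entry is $H_i(x+\sum_ja_j\otimes v_j)-H_i(x+a_i\otimes v_i)$. This is a telescoping sum of increments of $H_i$ in the directions $a_j\otimes v_j$ with $j\ne i$. When $x=\xi$, all these terms are controlled by~\eqref{eq:increment}, and therefore $\E\mathscr E(\xi,J)\le C\sum_{j\in J}\bar c_j$. If $J$ is a uniformly random set of $\ell$ indices, independent of $\xi$, then~\eqref{eq:interaction} gives
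\begin{equation}\label{eq:product}
\E\mathscr E(\xi,J)\le CN^{-\frac15}.
\end{equation}

\subsection{The increments are close to the net}
Let $\sigma\in(0,1)$ be a constant that will be chosen below, independently of $N$ and $H$. The constants $C$ do not depend on $\sigma$. Put
$$
\delta_j(x)\eqdef\big(\E|H_j(x+\sigma\gamma)-H_j(x)|^2\big)^{\frac12}.
$$
By Jensen's inequality, the first part of~\eqref{eq:hypotheses} and~\eqref{eq:gaussian norm}, for large $N$ and every $x\in\R^{2N}$,
\begin{equation}\label{eq:delta}
\Big(\frac1M\sum_{j=1}^M\delta_j(x)^2\Big)^{\frac12}\le M^{-\frac1p}\big(\E\|H(x+\sigma\gamma)-H(x)\|_p^p\big)^{\frac1p}\le\Lambda\big(M^{-\frac1p}+15\sigma\big)\le16\Lambda\sigma.
\end{equation}
For $a\in A$ define $\kappa_a:\R^2\to\R$ by $\kappa_a(\zeta)=\exp(\langle a,\zeta\rangle/\sigma-|a|^2/(2\sigma^2))$. Translating the Gaussian measure by $a\otimes v_j/\sigma$ gives
$$
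\E H_j(x+a\otimes v_j+\sigma\gamma)-H_j(x)=\E\big[\big(H_j(x+\sigma\gamma)-H_j(x)\big)\kappa_a(\gamma(v_j))\big].
$$
The left hand side is within distance $\delta_j(x+a\otimes v_j)$ of $\theta_j(x,a)$. Choose a smooth compactly supported $\omega_a:\R^2\to\R$ whose distance from $\kappa_a$, in $L_2$ of the standard Gaussian measure on $\R^2$, is at most $1$. Define $y(x,a)\in(\R^d)^M$ by
$$
y_j(x,a)\eqdef\E\big[\big(H_j(x+\sigma\gamma)-H_j(x)\big)\omega_a(\gamma(v_j))\big].
$$
By the Cauchy--Schwarz inequality, $|\theta_j(x,a)-y_j(x,a)|\le\delta_j(x+a\otimes v_j)+\delta_j(x)$. Using~\eqref{eq:shift} and~\eqref{eq:delta}, we deduce that
\begin{equation}\label{eq:close}
\E\Big[\frac1M\sum_{j=1}^M\max_{a\in A}|\theta_j(\xi,a)-y_j(\xi,a)|\Big]\le C\sigma.
\end{equation}
By Fourier inversion, $\omega_a(\zeta)=\int_{\R^2}e^{i\langle\lambda,\zeta\rangle}\widehat\omega_a(\lambda)\,d\lambda$ with $\widehat\omega_a$ integrable. For fixed $\gamma$ and $\lambda$, the function $v\mapsto e^{i\langle\lambda,\gamma(v)\rangle}$ is of the form $\chi_h$. Hence $v\mapsto\omega_a(\gamma(v))$ has $\|\cdot\|_*$-norm at most $\|\widehat\omega_a\|_{L_1}$, which does not depend on $N$. By submultiplicativity and the last part of~\eqref{eq:hypotheses}, for large $N$ and every $x\in\R^{2N}$,
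\begin{equation}\label{eq:y small}
\|y(x,a)\|_*\le\|\widehat\omega_a\|_{L_1}N^2\sigma\,\E|\gamma|\le N^3.
\end{equation}

\subsection{Conclusion}
By~\eqref{eq:product}, \eqref{eq:close} and Markov's inequality, we can fix $x\in\R^{2N}$ such that
\begin{equation}\label{eq:good x}
\E_J\mathscr E(x,J)\le CN^{-\frac15}\qquad\text{and}\qquad\frac1M\sum_{j=1}^M\max_{a\in A}|\theta_j(x,a)-y_j(x,a)|\le C\sigma.
\end{equation}
By~\eqref{eq:y small} and~\eqref{eq:net}, there are $g_a:\Omega\to\R^d$, with coordinates in $\mathscr G$, such that $|g_a(v_j)-y_j(x,a)|\le\sqrt d/N\le\eta/2$ for all $a\in A$ and all $j$. Call $j$ \emph{good} if $|\theta_j(x,a)-g_a(v_j)|\le\eta$ for all $a\in A$. By~\eqref{eq:good x}, at most $2C\sigma M/\eta$ indices are not good. We choose $\sigma$ so that this number is at most $M/(4K)$.

By~\eqref{eq:frame} we have $\|\Phi(a\otimes v_j)\|_p\le2|a|$, so $|\theta_j(x,a)|\le\Lambda(1+2\rho)$ by~\eqref{eq:hypotheses}. Thus, for each good $j$, the vector $v_j$ belongs to the set~\eqref{eq:sets} for some $\psi\in\Psi$. Hence there is a single $\psi\in\Psi$ whose set $S\in\mathscr B$ contains $v_j$ for at least $M/(2|\Psi|)$ indices $j$. For $\tau\in\T$, let $I_\tau$ be the set of good indices $j$ with $v_j\in S$ and $\tau_j=\tau$. By (I),
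$$
|I_\tau|\ge\frac M{2K}-\frac MN-\frac M{4K}\ge\frac M{5K}.
$$
So a uniformly random set $J$ of $\ell$ indices contains $m$ elements of each $I_\tau$ with probability at least $(6K)^{-\ell}$. By~\eqref{eq:good x}, the probability that $\mathscr E(x,J)>1/2$ tends to $0$ as $N\to\infty$. We can therefore fix $J$ that consists of $m$ elements of each $I_\tau$ and satisfies $\mathscr E(x,J)\le1/2$. For $j\in J$ and $a\in A$ we have $|\theta_j(x,a)-\psi(a)|\le3\eta$. The left hand side of~\eqref{eq:local} is thus at most $1/2+3\eta\ell=1$.\qed

\begin{remark}
In Section~\ref{sec:no coarse}, the blocks after the $n$th enter only through property $(C_{q_{n+1}})$ of the norm $\tn{\cdot}$. The proof therefore applies unchanged when $Y$ is replaced by $Y\oplus_pZ$, where $Z$ is any Banach space with $(C_{2p})$. For example, $X$ does not embed coarsely into $Y\oplus L_r$ for any $2\le r\le400$, even though it embeds linearly into $Y\oplus Y$.
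\end{remark}

\end{document}
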